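\documentclass{amsart}

\usepackage{amsmath, amssymb, enumerate}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}

\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{On the orders of point stabilizers in primitive permutation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal bound in the Sims conjecture for all large subdegrees. If a finite primitive permutation group has a suborbit of sufficiently large length $d$, then its point stabilizers have order at most $d!\,(d-1)!$, with equality only for the automorphism group of the Odd graph of valency $d$. We also show that, for every nontrivial subdegree $d$, this order divides a bounded power of $d!$.
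\end{abstract}
\maketitle

\section{Introduction}

A suborbit of a transitive permutation group $G$ on a finite set $\Omega$ is an orbit of a point stabilizer $H=G_\alpha$. It is nontrivial if it differs from $\{\alpha\}$, and its length is called a subdegree. Sims conjectured that if $G$ is primitive, then $|H|$ is bounded in terms of any one nontrivial subdegree $d$, and he proved this for $d=3$ in~\cite{Sims}. Thompson~\cite{Th} showed that $H$ has a normal subgroup of prime power order whose index is bounded in terms of $d$. In the version due to Wielandt~\cite{W2} this index is at most $d!\,((d-1)!)^d$.

The conjecture was proved by Cameron, Praeger, Saxl, Seitz~\cite{CPSS} using the classification of finite simple groups. Kondrat'ev and Trofimov~\cite{KT} gave a stronger form, in which the pointwise stabilizer of a ball of radius $6$ in a vertex-primitive graph is trivial. Pyber and Tracey~\cite{PT} simplified the almost simple case of the proof.

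These results leave open the problem of how large $|H|$ can actually be. The general upper bounds known to us are all at least exponential in $d^2$, as is the index in the Thompson--Wielandt theorem. A much smaller lower bound comes from the Odd graph of valency $d$. Its vertices are the $(d-1)$-subsets of a set of size $2d-1$, two subsets being adjacent if they are disjoint. The group $\Sym(2d-1)$ is primitive on the vertices, with point stabilizer $\Sym(d)\times\Sym(d-1)$. In this paper we show that this example is extremal.

\begin{theorem}\label{main}
There exists a universal constant $d_0$ with the following property. If $G$ is a finite primitive permutation group with point stabilizer $H$ and a suborbit of length $d\geq d_0$, then
$$|H|\leq d!\,(d-1)!.$$
Equality holds if and only if $G$ is $\Sym(2d-1)$ acting on $(d-1)$-subsets.
\end{theorem}

Note that some restriction on $d$ is necessary. For instance, $\mathrm{L}_2(17)$ acts primitively on the cosets of $\Sym(4)$ and has a suborbit of length $3$. We do not compute $d_0$.

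Our second result is modelled on a theorem of Mar\'oti and Skresanov~\cite{MS}. Let $v_p(N)$ be the exponent of the prime $p$ in the integer $N$. They proved that in a completely reducible linear group of dimension $n$ and characteristic $p$, the composition factors not of Lie type in characteristic $p$ contribute at most $C(n-1)/(p-1)$ to $v_p$ of the order. Their main point is that, by estimates of Artin and of Landazuri and Seitz, the $p$-part of the order of a group of Lie type is polynomial in its minimal degree unless $p$ is the defining characteristic.

We estimate $|H|$ one prime at a time in the same way, with the subdegree in place of the dimension. A permutation degree controls the defining characteristic as well, so no composition factor has to be excluded. This leads to the following result, which holds for all $d$.

\begin{theorem}\label{parts}
There exists a universal constant $C$ with the following property. Let $G$ be a finite primitive permutation group with point stabilizer $H$ and a nontrivial suborbit of length $d$.
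\begin{enumerate}[\normalfont(1)]
\item For every prime $p$ we have
$$v_p(|H|)\leq C\cdot\frac{d-1}{p-1}.$$
Moreover, $|H|$ divides $(d!)^C$.
\item Either $|H|\leq C^d\,d!$, or $G$ has socle $\Alt(2e-1)^m$ in product action on $m$-tuples of $(e-1)$-subsets, for some $e\geq3$ and $m\geq1$.
\end{enumerate}
\end{theorem}

In particular, the normal subgroup in Thompson's theorem has order at most exponential in $d$. The symmetric group of degree $d+1$ shows that both parts are best possible up to the value of $C$.

As an application, we obtain a sharp bound for the number of automorphisms of a vertex-primitive graph.

\begin{corollary}\label{cor}
If $d$ is sufficiently large, then a vertex-primitive graph of valency $d$ on $N$ vertices has at most $N\cdot d!\,(d-1)!$ automorphisms. Only the Odd graph attains this bound.
\end{corollary}

Like~\cite{CPSS}, our proofs use the O'Nan--Scott theorem and the classification of finite simple groups. We do not assume the Sims conjecture or the Thompson--Wielandt theorem.

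\section{Bounds on prime divisors and normal subgroups of a point stabilizer}

In this section we fix notation and prove the estimates on which the later case analysis rests. The letter $C$ denotes a universal constant whose value may change from line to line.

From now on $G$ is primitive on a finite set $\Omega$, the stabilizer $H=G_\alpha$ is nontrivial, and $\Delta$ is a nontrivial suborbit of length $d$. Let $Q$ be the kernel of the action of $H$ on $\Delta$, so $|H:Q|$ divides $d!$. Choose $g\in G$ with $\beta=\alpha^g\in\Delta$, and write $\wt X=X^g$ for $X\leq H$. The group $K=H\cap\wt H=G_{\alpha\beta}$ has index $d$ in both $H$ and $\wt H$. Interchanging $\alpha$ and $\beta$ replaces $\Delta$ by the paired suborbit, which has the same length.

Since $H$ is a nontrivial core-free maximal subgroup, we have $H\neq\wt H$. Thus $d\geq2$ and $G=\langle H,\wt H\rangle$, and therefore
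\begin{equation}\label{star}
\text{no nontrivial subgroup is normal in both $H$ and $\wt H$.}
\end{equation}

The first lemma goes back to Jordan, see~\cite[Section 18]{W1}.

\begin{lemma}\label{jordan}
Every simple section of $H$ has a proper subgroup of index at most $d$. In particular, every prime divisor of $|H|$ is at most $d$, and if $\Alt(t)$ is a section of $H$ with $t\geq5$, then $t\leq d$.
\end{lemma}
\begin{proof}
Let $X\leq H$ be minimal subject to having the given simple group as a quotient $X/Y$. Then $Y$ lies in the Frattini subgroup of $X$. The orbital digraph with arc set $(\alpha,\beta)^G$ is strongly connected, so $X$ fixes some vertex and moves one of its $d$ out-neighbours. Hence $X$ has a proper subgroup $X_0$ of index at most $d$, and $X_0Y/Y$ is proper in $X/Y$.
\end{proof}

By Lemma~\ref{jordan}, a nonabelian simple section of $H$ has a nontrivial complex representation of degree less than $d$. The bounds of Landazuri and Seitz, see~\cite[Table 5.3.A]{KL}, now give the following.

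\begin{lemma}\label{LS}
Let $S$ be a simple section of $H$ of Lie type.
\begin{enumerate}[\normalfont(1)]
\item If $S$ is classical, with natural module of dimension $m$ over the field of order $w$, then $w^m\leq d^C$.
\item If $S$ has rank at most $r$, then $|S|\leq d^{c}$, where $c$ depends only on $r$.
\end{enumerate}
\end{lemma}

Call a positive integer $M$ \emph{thin} if
$$M\leq C^d\qquad\text{and}\qquad v_p(M)\leq C\cdot\frac dp\quad\text{for every prime }p.$$
Divisors of thin numbers are thin, and so are products of a bounded number of thin numbers. We will apply these operations only a bounded number of times, so the constant stays universal.

\begin{lemma}\label{thin}
Let $c$ be a fixed positive integer. The following numbers are thin, with a constant depending only on $c$.
\begin{enumerate}[\normalfont(1)]
\item The number $c^t$, where $t\leq d$.
\item The order of an abelian subgroup of $\Sym(d)$.
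\item A divisor of $|H|$ which is at most $d^c$.
\item A common divisor of $|H|$ and $c\,|\GL_m(w)|^c$, where $w^m\leq d^c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is clear. The order of an abelian subgroup of $\Sym(d)$ is at most the product of its orbit lengths, hence at most $2^d$. It also divides $d!$, and $v_p(d!)\leq 2d/p$ by Legendre's formula. This proves (2).

Let $M$ be as in (3) or (4). By Lemma~\ref{jordan} only primes $p\leq d$ divide $M$. We claim that for these primes
\begin{equation}\label{square}
v_p(M)\leq c_1\Big(\frac{\log d}{\log p}\Big)^2,
\end{equation}
where $c_1$ depends only on $c$. This is immediate in case (3). In case (4), if $p$ does not divide $w$, then Artin's estimate~\cite{Artin}, in the form given in~\cite[Lemma 2.1]{MS}, yields
$$v_p(|\GL_m(w)|)=v_p\Big(\prod_{i=1}^m(w^i-1)\Big)\leq \frac{2m\log(w+1)}{\log p}\leq 4c\,\frac{\log d}{\log p}.$$
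If $p$ divides $w$, then
$$v_p(|\GL_m(w)|)=\binom m2\frac{\log w}{\log p}\leq\Big(\frac{m\log w}{\log p}\Big)^2\leq c^2\Big(\frac{\log d}{\log p}\Big)^2.$$
This proves~\eqref{square}.

The function $x/\log^2x$ is increasing for $x\geq 8$, so $(\log d/\log p)^2\leq Cd/p$ for all $p\leq d$. Furthermore, $\sum_{p\leq d}1/\log p\leq Cd/\log^2d$ by Chebyshev's bound for the number of primes. Thus~\eqref{square} gives both $v_p(M)\leq Cc_1d/p$ and $\log M\leq Cc_1d$.
\end{proof}

The next two lemmas exploit~\eqref{star}. Arguments of this type are standard in work on the Sims conjecture, compare~\cite{W2,CPSS,PT}.

\begin{lemma}\label{abelian}
Let $N$ be a normal subgroup of $G$. Let $A\leq H\cap N$ be an abelian normal subgroup of $H$ generated by $r$ elements, and set $j=|H\cap N:A|$. Then $|A|\leq(dj)^{r^2}$.
\end{lemma}
\begin{proof}
Put $e=|A:A\cap\wt A|$. Since $|A:A\cap K|\leq d$ and $A\cap K\leq\wt H\cap N$, we have $e\leq dj$. The $e$-th power of every element of $A$ lies in $\wt A$.

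Fix a prime $p$ and let $a=v_p(e)$. Let $P$ be the Sylow $p$-subgroup of $A$, and let $V_i$ be the group of elements of order at most $p$ among the $p^i$-th powers in $P$. Each $V_i$ is normal in $H$, and $V_{i+a}\leq\wt V_i$. If $V_{i+a}=V_i$, then $V_i=\wt V_i$ by comparing orders, so $V_i=1$ by~\eqref{star}. As $|V_0|\leq p^r$, it follows that $V_{ra}=1$. Hence the exponent of $A$ divides $e^r$, and $|A|\leq e^{r^2}$.
\end{proof}

Recall that a component of a finite group is a quasisimple subnormal subgroup. A component either lies in a given normal subgroup or centralizes it.

\begin{lemma}\label{components}
Let $E$ be the product of a conjugacy class of components of $H$, and suppose that $C_H(E)$ is solvable. Then, after possibly interchanging $\alpha$ and $\beta$, we have $Q\leq C_H(E)$. In particular, $|H|$ divides $d!\,|C_H(E)|$.
\end{lemma}
\begin{proof}
Suppose that both $E$ and $\wt E$ lie in $K$. Then $E$ is normal in $K$, and the components of $\wt E$ are components of $K$. None of them centralizes $E$, so $\wt E\leq E$. Thus $\wt E=E$, contrary to~\eqref{star}.

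By symmetry we may therefore assume that $E\not\leq K$. Then $E\not\leq Q$. Since $Q$ is normal in $H$, it contains no component of $E$, and so it centralizes all of them.
\end{proof}

\section{Almost simple groups}

In this section $G$ is almost simple with socle $G_0$, and $H_0=H\cap G_0$. The main result is Proposition~\ref{almost}. We begin with groups of bounded rank, where the bound is polynomial.

\begin{proposition}\label{bounded}
If $G_0$ is of Lie type and of rank at most $r$, then $|H|\leq d^{c}$, where $c$ depends only on $r$.
\end{proposition}
\begin{proof}
In this proof $c$ denotes various constants depending on $r$. Since $d\geq2$, we may ignore finitely many groups. Let $G_0$ be defined over the field of order $q$ and characteristic $\ell$.

If $O_\ell(H_0)\neq1$, then $H_0$ is a parabolic subgroup of $G_0$ by the Borel--Tits theorem~\cite[Section 3.1]{GLS} and the maximality of $H$. By the Bruhat decomposition, every orbit of a Sylow $\ell$-subgroup of $H_0$ on $\Omega\setminus\{\alpha\}$ has length at least $q$. Hence $q\leq d$, and $|H|\leq|\Aut(G_0)|\leq d^c$.

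Assume that $O_\ell(H_0)=1$. The group $H_0$ embeds in $\GL_n(\overline{\mathbb F}_\ell)$ for some $n\leq c$. By Larsen and Pink~\cite[Theorem 0.2]{LP}, it has normal subgroups $\Gamma_2\leq\Gamma_1$ such that $|H_0:\Gamma_1|\leq c$, the quotient $\Gamma_1/\Gamma_2$ is a direct product of simple groups of Lie type in characteristic $\ell$, and $\Gamma_2$ is abelian. For a prime $p\neq\ell$, the $p$-subgroups of $H_0$ are monomial, so their sections are generated by $2n$ elements. Taking $p\in\{2,3,5\}$, we see that the number and the ranks of the simple factors of $\Gamma_1/\Gamma_2$ are at most $c$. Thus $|H_0:\Gamma_2|\leq d^c$ by Lemma~\ref{LS}~(2).

By the Chermak--Delgado theorem~\cite[Theorem 1.41]{Is}, the group $H_0$ has a characteristic abelian subgroup $A$ of index at most $|H_0:\Gamma_2|^2$. It is an $\ell'$-group, so it is generated by $n$ elements. Lemma~\ref{abelian} with $N=G_0$ gives $|H_0|\leq d^c$.

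The group $\Out(G_0)$ has a cyclic subgroup of index at most $c$. Hence $H$ has a cyclic subgroup of index $j\leq c\,|H_0|$. By a theorem of Lucchini~\cite[Theorem 2.20]{Is}, the core of this subgroup has index at most $j^2$ in $H$. Lemma~\ref{abelian} with $N=G$ now gives $|H|\leq dj^4\leq d^c$.
\end{proof}

Let us say that the pair $(G,\Delta)$ is \emph{small} if $|H|$ divides $d!\,M$ for some thin number $M$.

\begin{proposition}\label{almost}
If $G$ is almost simple, then either $(G,\Delta)$ is small, or $G$ is $\Alt(2d-1)$ or $\Sym(2d-1)$ acting on $(d-1)$-subsets and $\Delta$ consists of the subsets disjoint from $\alpha$.
\end{proposition}
\begin{proof}
We may ignore finitely many groups, and Proposition~\ref{bounded} and Lemma~\ref{thin}~(3) deal with groups of bounded rank. So $G_0$ is an alternating group of degree $n$ or a classical group of dimension $n$, where $n$ is larger than a suitable universal constant. We divide the argument into five steps.

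\medskip
\noindent\textbf{Step 1: $G_0=\Alt(n)$ and $H$ is intransitive.}
Here $\Omega$ is the set of $k$-subsets for some $k<n/2$, and $d=\binom ki\binom{n-k}i$ with $1\leq i\leq k$. If $k=1$, then $d=n-1$ and $|H|$ divides $d!$. Let $k\geq2$. If $i<k$, then $d\geq k(n-k)\geq n$. If $i=k\leq n-k-2$, then $d\geq\binom{n-k}2\geq n$. In both cases $|H|$ divides $d!$. The remaining case $i=k=n-k-1$ is the exception in the statement.

\medskip
\noindent\textbf{Step 2: $G_0=\Alt(n)$ and $H$ is transitive.}
By the description of the maximal subgroups in~\cite{LPS1}, one of the following holds:
\begin{enumerate}[(a)]
\item $H=(\Sym(a)\wr\Sym(b))\cap G$ with $n=ab$ and $a\leq4$;
\item $H=\mathrm{AGL}_m(p)\cap G$ with $n=p^m$;
\item $H$ has a normal subgroup $T^k$ with trivial centralizer, where $T$ is nonabelian simple, and $H$ is transitive on the factors unless $k=2$.
\end{enumerate}
In case (a) we have $b\leq d$ by Lemma~\ref{jordan}, and $|H|$ divides $24^b\,b!$. In case (b) we have $p\leq d$, and $\mathrm{L}_m(p)$ is a section of $H$ if $m\geq2$. So $p^{m+1}\leq d^C$, and $|H|$ is thin by Lemma~\ref{thin}~(4), since it divides $|\GL_{m+1}(p)|$.

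In case (c), if $H$ is transitive on the factors, then $|H|$ divides $d!$ by Lemma~\ref{components}. Otherwise $H$ has exactly two minimal normal subgroups $T_1$ and $T_2$. We may assume that $Q\neq1$, say $T_1\leq Q$. Then $T_1\leq\wt H$, and $T_1\leq\wt T_1\times\wt T_2$ because $\Out(T)$ is solvable. By~\eqref{star}, the group $T_1$ is neither of the two factors, so it is a diagonal subgroup and is self-normalizing in $\wt T_1\times\wt T_2$. As $K$ normalizes $T_1$, we get $d\geq|T|$. Since $T$ is $2$-generated, $|H|\leq|\Aut(T)|^2\leq d^4$, and $|H|$ is thin.

\medskip
In the remaining steps $G_0$ is classical. Let its natural module $V$ have dimension $n$ over the field of order $q=\ell^f$, so that $q$ is a square in the unitary case. We have
\begin{equation}\label{out}
|\Out(G_0)|=\delta f\qquad\text{with}\qquad\delta\leq\min\{2n,\,8q\}.
\end{equation}
By Aschbacher's theorem~\cite[Theorem 1.2.1]{KL}, either $H$ is almost simple or it belongs to one of the classes $\cC_1,\dots,\cC_8$. In the first case $|H|$ divides $d!$ by Lemma~\ref{components}. For the definitions of the classes and the structure of their members we use~\cite[Chapter 4]{KL}. In the classes $\cC_2$ and $\cC_7$, let $t$ be the number of summands and of tensor factors, respectively.

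\medskip
\noindent\textbf{Step 3: $H$ is not a member of $\cC_2$ or $\cC_7$ with $t\geq5$.}
First let $H$ be a member of $\cC_3$ whose extension field has degree $n$. Then $n$ is a prime, and $H_0$ has a cyclic subgroup $A$ of index $n$ which is normal in $H$ and has order at least $q$. Lemmas~\ref{jordan} and~\ref{abelian} give $n\leq d$ and $q\leq|A|\leq d^2$. Hence $|H|\leq d^C$ by~\eqref{out}, and $|H|$ is thin.

In all other cases define $m$ and $w$ by the following table.
\begin{center}
\begin{tabular}{l|l|l}
Class & $m$ & $w$\\ \hline
$\cC_1$, $\cC_2$, $\cC_3$, $\cC_8$ & $n$ & $q$\\
$\cC_4$, $\cC_7$ & largest dimension of a tensor factor & $q$\\
$\cC_5$, subfield of prime index $s$ & $n$ & $q^{1/s}$\\
$\cC_6$, $n=r^a$ with $r$ prime & $2a+1$ & $r$
\end{tabular}
\end{center}
In each row $|H_0|$ divides $24\,|\GL_m(w)|^4$. Also, $H_0$ has a classical simple section whose natural module has at least $w^{m/C}$ elements. Indeed, in $\cC_3$ this section comes from the classical group over the extension field, and in $\cC_6$ it is $\mathrm{PSp}_{2a}(r)$ or $\Omega^{\pm}_{2a}(2)$. In the other classes it is a classical group of dimension at least $m/4$ over the field of order $w$. Therefore $w^m\leq d^C$ by Lemma~\ref{LS}~(1), and $|H_0|$ is thin by Lemma~\ref{thin}~(4).

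By Lemma~\ref{thin}~(3) it remains to check that $|H:H_0|\leq d^C$. In the first two rows this follows from~\eqref{out}, as $q\leq d^C$. In the third row $|H:H_0|$ divides $\delta\cdot(f/s)\cdot s$, where $\delta\leq2m$ and $f/s\leq\log_2w$. The prime $s$ is either at most $d$ or does not divide $|H|$, so the bound follows. In the last row $n\leq d^C$, and $f\leq r$ by the definition of $\cC_6$. Thus $|H|$ is thin in all cases.

\medskip
From now on $t\geq5$. The group $\Alt(t)$ is a section of $H$, so $t\leq d$. Let $L$ be the group $\mathrm{SL}(V)$, $\mathrm{SU}(V)$, $\mathrm{Sp}(V)$ or $\Omega(V)$ with $L/Z(L)=G_0$. If $H$ is in $\cC_2$, then the preimage of $H_0$ in $L$ is $L\cap(X\wr\Sym(t))$, where $X$ is the full linear or isometry group of one summand. This preimage contains the group $\Alt(t)$ permuting the summands.

\medskip
\noindent\textbf{Step 4: $H$ is in $\cC_7$, or $H$ is in $\cC_2$ and $X$ is nonsolvable.}
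Let $E$ be the subgroup of $H_0$ generated by the perfect residuals of the classical groups on the $t$ factors or summands. It is the product of a conjugacy class of components of $H$. (For $X=\mathrm{O}^+_4(q)$ each summand gives two components. These are interchanged by an element of $L$ acting as a reflection on each of two summands.) Lemma~\ref{LS}~(1) gives $q\leq d^C$, so $|H:H_0|$ is thin by~\eqref{out}.

In $\cC_7$ the preimage of $E$ is absolutely irreducible, so $C_{H_0}(E)=1$. In $\cC_2$ the summands are pairwise nonisomorphic absolutely irreducible modules for the preimage of $E$. Thus $C_{H_0}(E)$ is abelian of order dividing $u^t$, where $u$ is the number of scalars in $X$. In both cases $C_H(E)$ is solvable. By Lemma~\ref{components} we may assume that $Q\leq C_H(E)$, and it suffices to show that $u^t$ is thin in the case of $\cC_2$.

For symplectic and orthogonal groups we have $u\leq2$. For linear and unitary groups, the matrices $\mathrm{diag}(x,x^{-1},1,\dots,1)$ on the individual summands, with $x^u=1$, generate an abelian subgroup of $E$. Its image in $E/Z(E)$ has order divisible by $(u/\gcd(u,2))^t$. Since $E\cap Q\leq Z(E)$, this number divides the order of an abelian subgroup of $\Sym(\Delta)$. So $u^t$ is thin by Lemma~\ref{thin}~(1) and~(2).

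\medskip
\noindent\textbf{Step 5: $H$ is in $\cC_2$ and $X$ is solvable.}
The order of $H_0$ divides $|X|^t\,t!$. Suppose first that $X$ is neither a linear or unitary group of dimension $1$ nor an orthogonal group of dimension $2$. Then either $q\leq9$ and the summands have dimension at most $4$, or $X=\mathrm{O}_1(q)$, in which case $q$ is prime by the definition of $\cC_2$. So $|X|$ and $f$ are bounded and $n\leq4d$. By~\eqref{out} and Lemma~\ref{thin}, the pair $(G,\Delta)$ is small.

In the remaining cases let $U=X$ if the summands have dimension $1$, and let $U$ be the group of rotations in $X$ otherwise. Then $U$ is cyclic, of order $u$ say, with $|X|\leq 2u$ and $q\leq(u+1)^2$. It is enough to prove that $u^t$ is thin, for then $f\leq Cd$ and $|H:H_0|\leq d^C$ by~\eqref{out}.

Let $A=L\cap U^t$, and write its elements as $x=(x_1,\dots,x_t)$. The order of $A$ is divisible by $u^{t-1}$. Let $B$ be the kernel of the action of $A$ on $\Delta$. It is normalized by $\Alt(t)$, so the order $v$ of the cyclic group $\{x_i/x_j\mid x\in B\}$ is the same for all $i\neq j$. The order of $B$ divides $uv^{t-1}$, and hence
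\begin{equation}\label{torus}
u^{t-2}\quad\text{divides}\quad|A:B|\cdot v^{t-1}.
\end{equation}
The number $|A:B|$ is thin by Lemma~\ref{thin}~(2), and $u^t$ divides $(u^{t-2})^2$. By~\eqref{torus} we are done if $v\leq2\cdot12!$.

Assume that $v>2\cdot12!$. After extending scalars, $V$ is a direct sum of a set $\mathcal L$ of $n$ lines on which $U^t$ acts by the characters $x_i$, or by the characters $x_i^{\pm1}$ in the orthogonal case. The preimage of $H_0$ permutes $\mathcal L$. Likewise, the preimage of $\wt H_0$ permutes a set $\wt{\mathcal L}$ of $n$ independent lines.

Given $i\neq j$, choose distinct $a,b\notin\{i,j\}$ and $x\in B$ such that $x_a/x_i$ has order $v$. The commutator of $x$ with a suitable $3$-cycle on $\{i,a,b\}$ is an element $y\in B$ such that $y_i$ has order $v$ and $y_h=1$ for $h\notin\{i,a,b\}$. The fixed space of $y$ has codimension at most $6$. As $y$ fixes $\beta$, it permutes $\wt{\mathcal L}$, and a cycle of length $k\geq2$ contributes at least $k-1\geq k/2$ to that codimension. So $y$ moves at most $12$ lines of $\wt{\mathcal L}$, and $z=y^{12!}$ fixes all of them. Note that $z_i^2\neq1$ and $z_j=1$.

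It follows that the $n$ characters above remain distinct on the group generated by all these elements $z$. The only lines fixed by this group are therefore the members of $\mathcal L$, so $\wt{\mathcal L}=\mathcal L$. The set $\mathcal L$ determines the decomposition of $V$: in the orthogonal case the summands are spanned by the pairs of lines that are not perpendicular. Hence $\wt H_0=H_0$, contrary to~\eqref{star}.
\end{proof}

\section{Proofs of the main results}

Both theorems will follow from the next statement.

\begin{proposition}\label{general}
Let $G$ be primitive with $H\neq1$. Then $(G,\Delta)$ is small, or there are integers $e\geq3$ and $m\geq1$ with $me\leq d$ such that
$$\Alt(2e-1)^m\leq G\leq\Sym(2e-1)\wr\Sym(m)$$
in product action on $m$-tuples of $(e-1)$-subsets. If $m=1$ in the second case, then $d=e$ and $\Delta$ consists of the subsets disjoint from $\alpha$.
\end{proposition}
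\begin{proof}
Suppose that $G$ has a regular normal subgroup $N$, and identify $\Omega$ with $N$ so that $H$ acts by conjugation. The subgroup generated by $\Delta$ is normalized by $H$, so it equals $N$ by primitivity. Thus $Q=1$ and $|H|$ divides $d!$. Otherwise, by the O'Nan--Scott theorem~\cite{LPS2}, the group $G$ is almost simple, or of simple diagonal type, or it has a product action built from a group of one of these two types. The almost simple case is Proposition~\ref{almost}.

\medskip
\noindent\textbf{Simple diagonal type.}
Here the socle is $T^k$ with $T$ nonabelian simple, and $\Omega$ is the set of right cosets of the diagonal subgroup $D\cong T$. We have $D\leq H\leq\Aut(T)\times\Sym(k)$, and $H$ is primitive on the $k$ factors.

The stabilizer in $D$ of a point $D(t_1,\dots,t_k)\in\Delta$ centralizes every $t_i^{-1}t_j$, and these elements are not all trivial. So $D$ acts faithfully on each of its orbits in $\Delta$. Let there be $b$ such orbits. They have a common length $h=d/b$, and $h$ is at least the size of some nontrivial conjugacy class of $T$.

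The group $T$ has a faithful primitive action of some degree $a\leq h$. By Praeger and Saxl~\cite{PS}, either $|T|<4^a$ or $T=\Alt(a)$. In the second case $h\geq\binom a2$, so $|T|\leq2^h$. In both cases $|T|^b\leq4^d$. Since $|T|^b$ also divides $(h!)^b$, and hence $d!$, this number is thin.

It remains to embed $Q$ in $T^b$. As $Q\cap D=1$, the group $Q$ centralizes $D$, so $Q\leq\Sym(k)$. Choose one point $\gamma=D(t_1,\dots,t_k)$ in each $D$-orbit on $\Delta$. For $\pi\in Q$ there is a unique $c_\gamma(\pi)\in T$ with $t_{i\pi}=c_\gamma(\pi)^{-1}t_i$ for all $i$, and $c_\gamma\colon Q\to T$ is a homomorphism.

Each point of $\Delta$ defines a partition of $\{1,\dots,k\}$ by equality of its coordinates. This partition has at least two parts and depends only on the $D$-orbit of the point. The common refinement of these partitions is $H$-invariant, so it consists of singletons. An element in the kernel of all $b$ maps $c_\gamma$ fixes every part of every partition, and is therefore trivial. Hence $|Q|$ divides $|T|^b$, and $(G,\Delta)$ is small.

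\medskip
\noindent\textbf{Product action.}
Here $\Omega=\Gamma^m$ with $m\geq2$, and $G\leq G_1\wr\Sym(m)$. The group $G_1$ is primitive on $\Gamma$, of almost simple or simple diagonal type, with nonregular socle $N_1$. The socle of $G$ is $N_1^m$, and $G$ is transitive on the coordinates. By~\cite{Ko} we may assume that the stabilizer in $G$ of the first coordinate induces $G_1$ on it.

Take $\alpha=(\gamma,\dots,\gamma)$, and set $H_1=(G_1)_\gamma$ and $Y=H_1\cap N_1$. Since $G=N_1^mH$, the group $H$ is transitive on the coordinates, and its stabilizer of the first coordinate induces $H_1$. Moreover, $Y^m\leq H\leq H_1\wr\Sym(m)$, and $Y$ fixes no point of $\Gamma$ other than $\gamma$.

All points of $\Delta$ differ from $\alpha$ in the same number $j\geq1$ of coordinates. By transitivity, exactly $dj/m$ of them differ from $\alpha$ in the first coordinate. The first entries of these points form an $H_1$-invariant set, which contains a nontrivial suborbit $\Delta_1$ of $G_1$, of length $d_1$ say. Applying $Y$ in the other coordinates shows that each of these entries occurs at least $2^{j-1}\geq j$ times. Hence $dj/m\geq d_1j$, that is, $d\geq md_1$.

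If $(G_1,\Delta_1)$ is the exception in Proposition~\ref{almost}, we get the second case of the statement with $e=d_1$. Otherwise $|H_1|$ divides $d_1!\,M_1$, where $M_1\leq C^{d_1}$ and $v_p(M_1)\leq Cd_1/p$ for all $p$. Then $|H|$ divides $(d_1!)^m\,m!\,M_1^m$. As $(d_1!)^m\,m!$ divides $d!$ and $M_1^m$ is thin, $(G,\Delta)$ is small.
\end{proof}

\noindent{\it Proof of Theorem~\ref{parts}.}
We may assume that $H\neq1$. Part (2) is contained in Proposition~\ref{general}. In the second case of that proposition $|H|$ divides $(e!)^{2m}\,m!$, which divides $(d!)^2$. So in both cases $v_p(|H|)\leq Cd/p$ for every prime $p$. If $p>d$, then $v_p(|H|)=0$ by Lemma~\ref{jordan}. If $p\leq d$, then
$$\frac dp\leq\frac{d-1}{p-1}\qquad\text{and}\qquad\frac dp\leq2\Big\lfloor\frac dp\Big\rfloor\leq2v_p(d!).$$
This gives both assertions of (1). \qed

\medskip
\noindent{\it Proof of Theorem~\ref{main}.}
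Write $F(d)=d!\,(d-1)!$. If $(G,\Delta)$ is small, then $|H|\leq C^d\,d!$, which is less than $F(d)$ for large $d$. So assume that the second case of Proposition~\ref{general} holds. If $m=1$, then $|H|=F(d)$ for $G=\Sym(2d-1)$ and $|H|=F(d)/2$ for $G=\Alt(2d-1)$.

Let $m\geq2$. There are $(me)!/(e!)^m$ words in $m$ letters which use each letter $e$ times. They include the $(m!)^e$ concatenations of $e$ permutations of the letters. Since $e^m\geq me$, we obtain
$$F(d)\geq F(me)=\frac{((me)!)^2}{me}\geq\frac{(e!)^{2m}(m!)^{2e}}{e^m}=F(e)^m(m!)^{2e}>F(e)^m\,m!\geq|H|.$$
This completes the proof. \qed

\medskip
\noindent{\it Proof of Corollary~\ref{cor}.}
Let $G$ be the automorphism group of the graph, so $|G|=N|H|$. The neighbourhood of $\alpha$ contains a nontrivial suborbit of some length $d_1\leq d$. If $d_1<d_0$, then $|H|$ is bounded by Theorem~\ref{parts}, so it is less than $F(d)$ for large $d$. Otherwise $|H|\leq F(d_1)\leq F(d)$ by Theorem~\ref{main}. Equality forces $d_1=d$ and $G=\Sym(2d-1)$, with the neighbours of $\alpha$ being the subsets disjoint from it. The graph is then the Odd graph. \qed

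\begin{thebibliography}{99}

\bibitem{Artin} E. Artin, The orders of the classical simple groups. \emph{Comm. Pure Appl. Math.} \textbf{8} (1955), 455--472.

\bibitem{CPSS} P. J. Cameron, C. E. Praeger, J. Saxl, G. M. Seitz, On the Sims conjecture and distance transitive graphs. \emph{Bull. London Math. Soc.} \textbf{15} (1983), 499--506.

\bibitem{GLS} D. Gorenstein, R. Lyons, R. Solomon, \emph{The classification of the finite simple groups. Number 3.} Amer. Math. Soc., 1998.

\bibitem{Is} I. M. Isaacs, \emph{Finite group theory.} Amer. Math. Soc., 2008.

\bibitem{KL} P. Kleidman, M. Liebeck, \emph{The subgroup structure of the finite classical groups.} Cambridge University Press, 1990.

\bibitem{KT} A. S. Kondrat'ev, V. I. Trofimov, Stabilizers of graph vertices and a strengthened version of the Sims conjecture. \emph{Dokl. Math.} \textbf{59} (1999), 113--115.

\bibitem{Ko} L. G. Kov\'acs, Primitive subgroups of wreath products in product action. \emph{Proc. London Math. Soc.} \textbf{58} (1989), 306--322.

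\bibitem{LP} M. J. Larsen, R. Pink, Finite subgroups of algebraic groups. \emph{J. Amer. Math. Soc.} \textbf{24} (2011), 1105--1158.

\bibitem{LPS1} M. W. Liebeck, C. E. Praeger, J. Saxl, A classification of the maximal subgroups of the finite alternating and symmetric groups. \emph{J. Algebra} \textbf{111} (1987), 365--383.

\bibitem{LPS2} M. W. Liebeck, C. E. Praeger, J. Saxl, On the O'Nan--Scott theorem for finite primitive permutation groups. \emph{J. Austral. Math. Soc. Ser. A} \textbf{44} (1988), 389--396.

\bibitem{MS} A. Mar\'oti, S. V. Skresanov, On the orders of composition factors in completely reducible groups. arXiv preprint, 2023.

\bibitem{PS} C. E. Praeger, J. Saxl, On the orders of primitive permutation groups. \emph{Bull. London Math. Soc.} \textbf{12} (1980), 303--307.

\bibitem{PT} L. Pyber, G. Tracey, Some simplifications in the proof of the Sims conjecture. arXiv preprint, 2021.

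\bibitem{Sims} C. C. Sims, Graphs and finite permutation groups. \emph{Math. Z.} \textbf{95} (1967), 76--86.

\bibitem{Th} J. G. Thompson, Bounds for orders of maximal subgroups. \emph{J. Algebra} \textbf{14} (1970), 135--138.

\bibitem{W1} H. Wielandt, \emph{Finite permutation groups.} Academic Press, 1964.

\bibitem{W2} H. Wielandt, \emph{Subnormal subgroups and permutation groups.} Lecture notes, Ohio State University, 1971.

\end{thebibliography}

\end{document}
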